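\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\op}[1]{\textup{\textsc{#1}}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\plog}{\operatorname{polylog}N}

\begin{document}
\title{Dynamic Planar Nearest Neighbors in Logarithmic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A set of $n$ points in the plane can be maintained under insertions, deletions and exact Euclidean nearest neighbor queries in $O(\log n)$ expected amortized time per operation and $O(n)$ expected space. This time bound is optimal. It extends the bound of Brodal and Jacob for planar convex hulls to three-dimensional hulls of points on a paraboloid. The best published polylogarithmic bounds were $O(\log^2n)$ for queries and insertions, and $O(\log^3n\log\log n)$ for deletions.

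\textbf{Keywords:} Planar computational geometry, nearest neighbor, dynamic convex hull, data structure, decision trees
\end{abstract}
\maketitle

\section{Introduction}

When planar points are lifted to a paraboloid, finding a nearest neighbor becomes an extreme point query on a three-dimensional convex hull. For a static set this is no harder than querying a planar hull: after $O(n\log n)$ preprocessing, point location in the Voronoi diagram takes $O(\log n)$ time~\cite{Ki}.

Brodal and Jacob~\cite{BJ} showed that for planar hulls, logarithmic time per operation remains possible when points are inserted and deleted. Whether the same is true for planar nearest neighbors is Problem~63 of The Open Problems Project~\cite{TOPP}. Our main result is a positive answer, with amortization and randomization.

\begin{theorem}\label{thm:main}
There is a Las Vegas data structure that maintains a planar point set under insertions, deletions and nearest neighbor queries in $O(\log n)$ expected amortized time per operation, where $n$ is the current size of the set. Its expected space usage is $O(n)$.
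\end{theorem}

The model is the real RAM with the usual quadtree comparison (Section~\ref{sec:model}), and in this model the bound is tight (Section~\ref{sec:lb}). As one consequence, the nearest neighbor tour of $n$ points can be computed in $O(n\log n)$ expected time. The theorem does not cover hulls of arbitrary points in $\R^3$.

\subsection{Previous Work}

For planar hulls, the $O(\log^2n)$ update time of Overmars and van Leeuwen~\cite{OvL} was lowered to $O(\log^{1+\varepsilon}n)$ by Chan~\cite{Ch01} and finally to $O(\log n)$ in~\cite{BJ}, both amortized.

For nearest neighbors, Agarwal and Matou\v{s}ek~\cite{AM} obtained $O(\log n)$ queries with $O(n^\varepsilon)$ updates. Chan~\cite{Ch10} gave the first polylogarithmic solution, with $O(\log^2n)$ queries and $O(\log^6n)$ expected amortized updates. Kaplan et al.~\cite{KMRSS} reduced the update time to $O(\log^5n)$. Chan~\cite{Ch20} then reached $O(\log^2n)$ for queries and insertions and $O(\log^4n)$ for deletions. Wang~\cite{Wa} improved deletions to $O(\log^3n\log\log n)$ at the price of slower queries. Even without deletions, the best published insertion time compatible with $O(\log n)$ queries was $O(\log^{1+\varepsilon}n)$, due to Iacono and Nekrich~\cite{IN}.

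\subsection{Relation to Previous Work}

The outer frame follows~\cite{BJ}: the logarithmic method~\cite{BS} with degree $\log n$, chunks of polylogarithmic size, and two bootstrapping steps.

In Chan's structures a deletion forces many points to be reinserted, and each of them passes through the whole logarithmic method again. Our main contribution is a scheme in which the total movement is $O(1)$ per level and operation. Points are moved only when a query would otherwise have to look in too many places. A geometric lemma shows that a constant fraction of the moved points are about to be deleted, up to a small error term. Moves start short and double in length, so that points moved by mistake rarely travel far. The geometric lemma is related in spirit to the compact Voronoi diagrams of~\cite{MKS}.

Two further components adapt known ideas. The towers in Section~\ref{sec:selector} are Chan's hierarchies of shallow cuttings~\cite{Ch10,Ch20}, and keeping samples of old sets in young ones appears in~\cite{IN}. What we add is a way to search all towers at once in the presence of deletions. Section~\ref{sec:small} uses the amortized searching of Chan and Zheng~\cite{CZ}, which goes back to Fredman~\cite{Fr}, together with the recursion of~\cite{AM}. Decision trees for tiny instances are precomputed as in~\cite{CZ,PR}.

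\subsection{Structure of the Article}

Section~\ref{sec:spec} fixes the model and the tools. Section~\ref{sec:overall} states the interfaces of the components and derives Theorem~\ref{thm:main} from them. Section~\ref{sec:geo} contains the geometry, and Sections~\ref{sec:layer}--\ref{sec:small} implement the components. Sections~\ref{sec:lb} and~\ref{sec:open} give the lower bound and open problems.

\section{Problem Specification}\label{sec:spec}

\subsection{Problem Definition}

We maintain a set $S$, initially empty, under \op{Insert}$(p)$, \op{Delete}$(p)$ and \op{Query}$(q)$, which returns the point of $S$ closest to $q$. All points and queries lie in a known square, scaled to be the unit square. We assume general position: no three points are collinear, no four are cocircular, and no query is equidistant from two points. Answers are then unique. The sequence of operations is therefore independent of our random choices, even if it depends on earlier answers.

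We rebuild everything after $n/2$ operations on a set of size $n$. It thus suffices to process a \emph{phase} of $N$ operations, starting from the empty set, in $O(N\log N)$ expected time. We may assume that $N$ exceeds any fixed constant.

\subsection{Computational Model}\label{sec:model}

We use the real RAM with $O(\log n)$-bit integer words and random integers. The \emph{Z-order} is the order in which a depth-first traversal of the quadtree visits the unit square, so every half-open dyadic square is an interval of it. We assume that two points can be compared in this order in constant time. This is standard for quadtree algorithms and holds, for example, for integer coordinates~\cite{Ch02}. We use no other non-algebraic operation on reals. The \emph{extent} of a finite set is the smallest Z-order interval containing it.

\subsection{Lifting and Tools}

The lift of $p$ is $\hat p=(p,|p|^2)$. The \emph{value} of $x=(u,z)\in\R^2\times\R$ at $q$ is $x(q)=z-2\langle q,u\rangle$. As $\hat p(q)=|p-q|^2-|q|^2$, the nearest neighbor is the point whose lift has the smallest value. The value of a finite set or a polytope is the smallest value of its points. We also view $x$ as a plane, the graph of $q\mapsto x(q)$. It is \emph{below} $(q,\theta)$ if $x(q)<\theta$, and it \emph{conflicts} with a triangle if it is below one of its corners.

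We use four known results.

\begin{description}
\item[Partitions~\cite{Ma}] Let $s\ge r\ge4$. A set of between $2s$ and $2rs$ points in $\R^3$, no four coplanar, can be split deterministically in $O(rs\log r)$ time into parts with sizes in $[s,2s)$. Each part lies in a closed polytope with $O(1)$ vertices, and every plane meets $O(r^{2/3})$ of the polytopes. (The original counts crossings of relatively open simplices. A plane that only touches a simplex crosses it after a small shift to one side. We clip the simplices to a bounding box.)

\item[Shallow cuttings~\cite{CT}] For $m>k$ planes one can compute, in $O(m\log m)$ time, a concave surface of $O(m/k)$ triangles over the unit square, with conflict lists. Each triangle conflicts with $O(k)$ planes, and every point with at most $k$ planes below it lies on or under the surface. (Take the upper hull of the corners of the cutting.) For $m\le k$ we use two triangles at infinite height.

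\item[Clarkson--Shor bounds~\cite{CS}] For $m$ halfspaces in general position in $\R^3$, only $O(mk^2)$ vertices of the arrangement lie in the interior of at most $k\ge1$ of them. A set of $m$ points has $O(mk^2)$ subsets of size at most $k$ that are cut off by a plane.

\item[Besicovitch covering {\cite[Theorem~2.7]{Mat}}] Given a finite planar set with an open disk centered at each point, one can select $O(1)$ families of pairwise disjoint disks that together cover the set. (Apply the closed version to slightly smaller disks and take a limit.)
\end{description}

\section{Overall Data Structure}\label{sec:overall}

\subsection{Selector Data Structure}

An \emph{object} is a set of at most $\Lambda$ points of $\R^3$. A \emph{selector} stores objects under insertions and deletions. Its query \op{Lowest}$(q)$ returns the $\kappa$ objects of smallest value at $q$, with ties broken by identifiers. We prove the following in Section~\ref{sec:selector}.

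\begin{theorem}\label{thm:selector}
For every constant $a$ there is a constant $a'$ such that the following holds for $\Lambda,\kappa\le\log^aN$. A fixed sequence of $U$ updates and $Q$ queries, with $U+Q=O(N)$, can be processed in expected time $O(U\log^{a'}N+Q(\log N+\kappa))$ and expected space $O(U\log^{a'}N)$.
\end{theorem}

\subsection{Layer Data Structure}

A \emph{layer} has integer parameters $s\ge r\ge12$ and $R,\Pi\ge2$. It partitions its points into \emph{chunks} of fewer than $2s$ points. Each chunk has a polytope with $O(1)$ vertices that contains its lifted points. Chunks are grouped into \emph{blocks} of at most $2r$ chunks, and each block belongs to one \emph{run} and one \emph{bucket}. A layer ignores deletions from $S$. Points leave it only when their chunk is \emph{ejected}. There are two operations, where $c$ is an absolute constant.

\begin{itemize}
\item \op{Add}$(Y)$ stores a set $Y$ of at most $2rs$ points, and may eject chunks. The caller guarantees that no position lies in the extents of more than $\Pi$ added sets.
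\item \op{Relieve} ejects $c$ given chunks. They must come from $c$ different buckets, or from $c$ different blocks of one run. Moreover, there must be a pair $(q,\theta)$ such that their polytopes have value at most $\theta$ at $q$, while no point of $S$ has value less than $\theta$.
\end{itemize}

We prove the following in Section~\ref{sec:layer}.

\begin{theorem}\label{thm:layer}
There are a deterministic layer and an absolute constant $C$ such that the following holds after $I$ calls to \op{Add}.
\begin{enumerate}
\item[(a)] The buckets are disjoint Z-order intervals, each containing the points of its blocks. The intervals change only by splitting, at most $3I/(r\Pi)$ times. A bucket holds $O(Rr\Pi)$ blocks, from $O(rR(r\Pi)^{1/R})$ runs.
\item[(b)] At most $RI$ blocks have been formed, in time $O(RI(rs\log(rs\Pi)+\log N))$. Apart from Z-order comparisons, only $O(RIrs\log r)$ steps involve reals.
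\item[(c)] No position lies in the extents of more than $2rR\Pi$ ejected chunks.
\item[(d)] Let $W$ be a time interval ending now, such that every point in the layer during $W$ was inserted into $S$ before $W$. Let $V$ count the ejections, during $W$, of points that are deleted by the end of $W$. Then at most $2V/s+CRr^{2/3}I$ chunks are ejected during~$W$.
\end{enumerate}
\end{theorem}

\subsection{Logarithmic Method with Return Paths}\label{sec:log}

Let $\lambda$ be $2$ or $\lceil\log N\rceil$, and let $L=\lceil\log_\lambda N\rceil$. Level~$0$ is a \emph{buffer}. For each \emph{level} $1\le j\le L$ and each \emph{grade} $t\ge0$ with $2^t\mid j$ there is a layer $(t,j)$. A chunk ejected from $(t,j)$ is added to layer $(t+1,j')$, where $j'$ is the largest multiple of $2^{t+1}$ smaller than $j$. If $j'=0$, its undeleted points go to the buffer. Thus $j-j'\in\{2^t,2^{t+1}\}$, and each layer is fed by at most two others.

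Fix a large constant $r_1$ and put $R=4\lceil\log r_1\rceil$, so that $4R\le r_1$ and $\varepsilon:=CRr_1^{-1/3}\le1/12$. Layers of grade $t$ have parameters $r_t,s_t,\Pi_t$ given by
\[
r_0=r_1\lambda^3,\quad r_t=r_1\ (t\ge1),\quad s_{t+1}=s_t/r_1,\quad \Pi_0=\lambda,\quad \Pi_{t+1}=4r_tR\Pi_t .
\]
Since $t\le\log L$, all $r_t$, $\Pi_t$ and $s_0/s_t$ are $\plog$, with exponents that do not depend on $s_0$. We choose $s_0=\plog$ large enough, and so that all $s_t$ are integers. Put $M=r_0s_0$.

\subsubsection*{Updates}
An inserted point goes to the buffer. A deleted point is marked, and is discarded if it is in the buffer. While the buffer has at least $M$ points we \emph{flush}. The $i$th flush has \emph{index} $j$, where $\lambda^{j-1}$ is the largest power of $\lambda$ dividing $i$. It takes $M$ points from the buffer and all undeleted points from the layers at levels below $j$, and resets these layers. It sorts the points in Z-order, cuts them into sets of $2M$ points (the last may be smaller), and adds these sets to layer $(0,j)$.

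The guarantee needed by \op{Add} holds. A layer of grade~$0$ receives fewer than $\lambda$ flushes between resets. Any other layer is reset whenever one of its feeders is, so Theorem~\ref{thm:layer}(c) applies.

\subsubsection*{Queries}
The \emph{units} are the nonempty buckets if $\lambda=\lceil\log N\rceil$, and the nonempty blocks if $\lambda=2$. Each unit is an object in a selector, consisting of the vertices of its polytopes. The undeleted points of each unit, and of the buffer, are kept in \emph{secondary structures} for nearest neighbor queries, which we specify later.

Choose $\mu_t$ such that any $\mu_t$ units of a layer of grade $t$ include $c$ from different buckets or $c$ blocks of one run. For buckets take $\mu_t=c$. For $\lambda=2$, Theorem~\ref{thm:layer}(a) allows $\mu_t=O((4r_1R)^{t/R})=O(2^{t/2})$. Let $\kappa$ be the sum of $\mu_t$ over all layers. There are at most $L/2^t$ layers of grade $t$, so $\kappa=O(L)$.

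\op{Query}$(q)$ calls \op{Lowest}$(q)$. Let $\theta$ be the largest value of a returned unit, or $\infty$ if there are fewer than $\kappa$ units. We search the returned units and the buffer. All other points have value at least $\theta$, so if the best point found has value at most $\theta$, it is the answer.

Otherwise no point of $S$ has value less than $\theta$, and some layer $(t,j)$ contributes at least $\mu_t$ of the returned units. Each of these has a chunk of value at most $\theta$. We call \op{Relieve} on $c$ suitable chunks, carry out the resulting additions and flushes, and restart the query.

All these steps are determined by the sequence of operations. So the selector and the secondary structures receive sequences that are independent of their random choices.

\subsubsection*{Analysis}
Let $I_t$ be the total number of additions to layers of grade $t$.

\begin{lemma}\label{lem:flow}
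In a phase, $\sum_t r_ts_tI_t=O(LN)$, and no flush has index above $L$.
\end{lemma}

\begin{proof}
Consider any finite part of the execution before a flush of index above $L$. Let $P_t$ be the number of chunks ejected from grade $t$. Put $\Phi_t=2^ts_tP_t$ and $\Phi=\sum_t\Phi_t$.

A point \emph{crosses} $j$ when it moves from a level at least $j$ to a level below $j$. There are at most $4\Phi$ crossings. Before each flush that brings a point to level $j$, the point was inserted or crossed $j$ anew. A flush of $z\ge M$ points makes at most $z/M$ additions. Hence
\[
MI_0\le LN+4\Phi .
\]

A \emph{$j$-period} lasts from the start of a flush of index at least $j$ until the start of the next one, or until the end of the execution. Points enter the levels $j,\dots,L$ from lower levels only in the flush that opens such a period. We can therefore apply Theorem~\ref{thm:layer}(d) to layer $(0,j)$ in each $j$-period, and to layer $(t,j)$, $t\ge1$, in each $(j+1)$-period. Let $V_t$ be the sum of the numbers $V$ for grade $t$.

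A point counted in $V_0$ at level $j$ crosses $j$ for the last time, because it is deleted before a flush can bring it back. So $V_0\le LN$. A point counted in $V_t$ at level $j$, with $t\ge1$, crossed $j+1,\dots,j+2^{t-1}$ when it entered the layer. For the same reason these were its last crossings of those levels. So $\sum_{t\ge1}2^{t-1}V_t\le LN$, and $\sum_{t\ge0}2^tV_t\le3LN$.

Between two resets, a layer of grade $0$ lives through at most $\lambda$ of its periods, and any other layer through one. We have $\lambda CRr_0^{2/3}=\varepsilon r_0$ and $I_t\le P_{t-1}$. Hence
\[
\Phi_0\le2V_0+\varepsilon MI_0,\qquad \Phi_t\le2^{t+1}V_t+2\varepsilon\Phi_{t-1}\quad(t\ge1).
\]
Summing gives $\Phi\le6LN+\varepsilon(LN+4\Phi)+2\varepsilon\Phi$, so $\Phi\le13LN$. Therefore $\sum_tr_ts_tI_t\le MI_0+\Phi=O(LN)$. The number of flushes is at most $I_0\le53LN/M<\lambda^L-1$, so index $L+1$ is never reached.
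\end{proof}

By Theorem~\ref{thm:layer}(b), a phase forms $O(LN/\min_ts_t)$ chunks. This also bounds the number of restarts and of selector updates. The size of the objects does not depend on $s_0$. We fix $s_0$ so large that there are at most $N$ restarts and the term $U\log^{a'}N$ of Theorem~\ref{thm:selector} is $O(N)$. The selector then takes $O(N\log N)$ expected time, and the queries search $O(LN)$ units in total.

\subsection{Bootstrapping}

\begin{lemma}\label{lem:boot}
There is a constant $a$ with the following property. If sets of at most $\log^aN$ points can be maintained in $O(\log\log N)$ expected amortized time per operation, then a phase takes $O(N\log N)$ expected time.
\end{lemma}

\begin{proof}
Take $\lambda=\lceil\log N\rceil$, so that $L=O(\log N/\log\log N)$. Use the assumed structure for each bucket, and for the fewer than $M$ points that stay in the buffer after flushing. These sets have size $\plog$. A point causes $O(1)$ secondary updates when it enters or leaves a layer. When a bucket splits we build two new structures, which by Theorem~\ref{thm:layer}(a) costs $O(r_ts_t)$ updates per addition. By Lemma~\ref{lem:flow} there are $O(LN)$ secondary operations in all.

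The layers take $O(LN\log\log N)$ time by Theorem~\ref{thm:layer}(b). A flush sorts the $M$ buffer points and each bucket, and then merges $O(L)$ sorted lists, one per layer. This takes $O(\log\log N)$ time per point.
\end{proof}

Each use of this lemma loses a constant factor, so we need a base case. The \emph{decision cost} of an algorithm counts only operations on reals, including Z-order comparisons, and random draws from ranges of size $N^{O(1)}$. All other work is free. Section~\ref{sec:small} proves the following, using $\lambda=2$.

\begin{lemma}\label{lem:small}
A phase can be processed online with expected decision cost $O(N\log N)$. The algorithm stores $O(N)$ reals in expectation, and does $2^{N^{O(1)}}$ free work between counted steps.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Two applications of Lemma~\ref{lem:boot} leave phases of length at most $m=(\log\log n)^{O(1)}$. For each $N\le m$, stop the algorithm of Lemma~\ref{lem:small} after $N^2$ counted steps and finish the phase by linear scans. By Markov's inequality the expected cost stays $O(N\log N)$.

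Unfold this algorithm into a tree that branches on the next operation, on the outcome of each comparison and on each random draw. Abandon branches that exceed the bound on free work, since no input follows them. A node stores one instruction on named real registers, or the index of an answer. The trees are built in $2^{m^{O(1)}}=o(n)$ time, once per top-level phase, and are shared by all small instances. An instance follows its tree in constant time per node, which gives the required base case.

For the space, each point lies in one chunk and one secondary structure per bootstrapping step. The selector and the remaining records take $O(N)$ expected space by the choice of $s_0$.
\end{proof}

\section{Geometry of Empty Halfspaces}\label{sec:geo}

An empty disk can pass close to many Z-order intervals. We show that a constant number of planes per interval, on average, shields all but $O(1)$ of them.

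\begin{lemma}\label{lem:sep}
Let $S_1,\dots,S_f\subset\R^3$ be finite and nonempty, with no four points of their union coplanar. Let $H_1,\dots,H_f$ be closed halfspaces such that $S_u$ lies in the interior of $H_u$ and outside $H_w$ for all $w\ne u$. Then there are convex polyhedra $Q'_u\supseteq S_u$, defined by $O(f)$ closed halfspaces in total, such that every closed halfspace that misses $\bigcup_uS_u$ meets at most three of them.
\end{lemma}

\begin{proof}
Assume $f\ge4$, and perturb the $H_u$ into general position. Let $Q_u$ be the closure of the set of points that lie in $H_u$ and in no other $H_w$. Its vertices lie in the interior of at most one halfspace, so by the Clarkson--Shor bound the $Q_u$ have $O(f)$ facets in total. For distinct $u,w,w'$, no line meets all of $Q_u$, $\conv S_w$ and $\conv S_{w'}$, since a plane would separate the middle point from the other two.

Let $P$ be the convex hull of all points, and give the points of $S_u$ color $u$. Call a facet of $P$ with three colors a \emph{junction}. The vertices of one color are cut off by a plane, so they are connected in the graph of $P$. Contracting them shows that the incidence graph of junctions and colors is planar. It is bipartite and junctions have degree three, so there are fewer than $2f$ junctions.

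A point \emph{sees} a facet if it lies strictly beyond its plane. Let $Q'_u$ consist of the points of $Q_u$ that see no junction with a vertex of color $u$.

\emph{Claim: no $x\in Q'_u$ sees a facet $F$ having two colors other than $u$.} Suppose it does. Then $F$ has no vertex of color $u$. Fix $p\in S_u$. The segment $xp\subseteq Q_u$ meets the plane of $F$ in a point $y$, and $y\notin F$ because $F$ misses $H_u$.

Within that plane, $y$ lies strictly beyond an edge of $F$ whose ends have different colors. This is clear if $F$ is a junction. Otherwise let $F=abz$, with $a$ and $b$ of the same color. If $y$ were beyond neither $az$ nor $bz$, the line $zy$ would meet the segment $ab$, which we have excluded.

Now $y$, and hence $x$, sees the other facet $F'$ at this edge. The facet $F'$ again has two colors other than $u$, and its plane meets $xp$ strictly closer to $p$. We could repeat this forever, but $P$ has finitely many facets. The claim follows.

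Let $H$ be a closed halfspace missing $P$. Choose an affine function $\varphi$ that is positive on $H$ and has maximum $0$ on $P$, attained at a point of some color $w$. Write $H_w=\{\psi\le0\}$ with $\psi$ affine. For $\alpha\ge0$ put
\[
\varphi_\alpha=\varphi+\alpha\psi+\beta(\alpha),\qquad \beta(\alpha)=-\max_{S_w}(\varphi+\alpha\psi).
\]
Then $\varphi_\alpha$ has maximum $0$ on $S_w$. Also $\beta(\alpha)\ge0$ tends to infinity, and $\varphi_\alpha\ge\varphi+\beta(\alpha)$ on $Q_u$ for $u\ne w$.

Take the first $\alpha$ for which $\varphi_\alpha$ vanishes at a point of another color $w'$. Then $\varphi_\alpha\le0$ on $P$, and it vanishes on an edge with colors $w$ and $w'$. So every point with $\varphi_\alpha>0$ sees one of the two facets at this edge. This includes all points of $H\cap Q'_u$ for $u\ne w$. By the claim, $H$ meets $Q'_u$ only if $u\in\{w,w'\}$.
\end{proof}

\begin{lemma}\label{lem:cells}
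Let a finite planar set $X$ in general position be partitioned into $f$ Z-order intervals, called \emph{cells}. One can assign planes to the cells, $O(f)$ in total, with the following property. Call a convex set \emph{tame} for a cell if it contains the lift of a point of that cell and meets none of that cell's planes. Then a closed halfspace that contains no lifted point of $X$ meets tame sets of at most $c_0$ cells, where $c_0$ is an absolute constant.
\end{lemma}

\begin{proof}
Assume $f\ge9$. A closed disk of radius $\rho$ meets at most four dyadic squares of side length in $[2\rho,4\rho)$. A cell that meets such a square without being contained in it contains the first or the last point of $X$ in the square. So the disk meets at most eight cells of diameter greater than $6\rho$.

For each $p\in X$ take the largest open disk centered at $p$ that meets at most eight cells. Its closure meets a cell whose diameter is at most six times the radius, and we charge the disk to that cell. Apply the Besicovitch theorem. The disks of one family are disjoint, so by comparing areas, $O(1)$ of them are charged to any cell. Hence $O(f)$ disks are selected.

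Assign each point to a selected disk containing it. Apply Lemma~\ref{lem:sep} to each family, with the lifts of the assigned sets and the halfspaces corresponding to the disks. Give the planes defining the polyhedron of a disk to each of the at most eight cells that meet the disk. A set that is tame for a cell then lies in the polyhedron of a disk meeting that cell. So each family contributes at most $24$ cells.
\end{proof}

\section{The Layer}\label{sec:layer}

We prove Theorem~\ref{thm:layer} with $c=2c_0$. Put $g=r\Pi$ and $d=\lceil g^{1/R}\rceil+1$.

\subsection{Construction}

To \emph{form a block} from at most $2rs$ points, we apply the partition theorem to their lifts. Fewer than $2s$ points become a single chunk, with its bounding box as polytope. That chunk is \emph{short} if it has fewer than $s$ points. The extent of a block is fixed when it is formed. A run is a set of blocks with disjoint extents. Initially there is one bucket, and the buckets are kept in a search tree.

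\op{Add}$(Y)$ forms an \emph{input block} from $Y$, and records its first point as a \emph{key} in the bucket containing that point. Keys are never removed. Then it takes three steps.

\begin{enumerate}
\item If the extent of the block is not inside the bucket, all its chunks are ejected. Otherwise the block becomes a \emph{young} run of rank $0$.
\item While the bucket has $d$ young runs of some rank $i$, they are replaced by one young run of rank $i+1$. Consider the union of the extents of the $d^{i+1}$ input blocks from which they descend. In each connected component of this union, the remaining points of the $d$ runs are sorted and cut into blocks of $2rs$ points, the last possibly smaller.
\item If the bucket has $g$ keys, it is split at the median key. Its runs stop being young and are never merged again. We eject all chunks of the blocks whose extent contains the new boundary, and of the blocks that have now lived through $r$ splits. Every other block goes to the half containing it.
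\end{enumerate}

\subsection{Analysis}

At most $\Pi$ keys coincide, so both halves of a split get at least $g/3$ keys. Thus, after the first split, the number of buckets is at most $3I/g$. Since $d^R>g$, all ranks are below $R$, and each input block contributes to at most $R$ runs. A bucket has at most $Rd$ young runs, and at most $Rd$ runs from each of its last $r$ splits. We need three counts.

\begin{enumerate}
\item[(F1)] \emph{At most $RI$ blocks are formed.} A component made of $z$ input blocks yields at most $z$ blocks.
\item[(F2)] \emph{A position lies in the extents of at most $R\Pi$ blocks ever formed.} A run has at most one such block, and has none unless one of its input blocks covers the position.
\item[(F3)] \emph{An interval with at most $g$ keys contains $O(Rg)$ blocks ever formed.} At most $g+\Pi$ input blocks meet the interval. A component with $z$ of them yields at most $2z$ blocks inside the interval.
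\end{enumerate}

These give (a) and (c). A merge sorts at most $2rsg$ points, so (F1) and the partition theorem give (b).

For (d), call a block \emph{stray} if its extent contains a bucket boundary present at the end of $W$. By (F2) there are $O(RI/r)$ stray blocks. By (F3), blocks live through $O(RI)$ splits in total, so $O(RI/r)$ blocks live through $r$ splits. These two kinds of blocks have $O(RI)$ chunks, which include all chunks ejected by \op{Add}.

It remains to count the chunks ejected by \op{Relieve}. Let $X$ be the set of points that are in the layer at some time in $W$ and are undeleted at its end. They belong to $S$ throughout $W$. Extend every polytope downwards by $\eta>0$, chosen so small that every plane still meets $O(r^{2/3})$ polytopes of a block. For each call in $W$, the halfspace $\{x:x(q)\le\theta-\eta\}$ then meets the $c$ polytopes and contains no lifted point of $X$.

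For the calls with different buckets, apply Lemma~\ref{lem:cells} to $X$, with the final buckets as cells. A block that is not stray lies in a single cell, and blocks from different buckets lie in different cells. By (F3), the number of their chunks that meet a plane of their cell is $O(I/g)\cdot O(Rg)\cdot O(r^{2/3})=O(Rr^{2/3}I)$.

For the calls within one run, apply Lemma~\ref{lem:cells} to the points of $X$ in that run, with its blocks as cells. By (F1), over all runs $O(Rr^{2/3}I)$ chunks meet a plane of their cell.

In each call at most $c/2$ chunks are tame. Each of the others is in a stray block, or meets a plane of its cell, or contains no point of $X$. A chunk of the last kind is one of at most $RI$ short chunks, or it contributes at least $s$ to $V$. So the calls eject at most $2V/s+O(Rr^{2/3}I)$ chunks. This proves Theorem~\ref{thm:layer}.

\section{The Selector}\label{sec:selector}

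We prove Theorem~\ref{thm:selector}. Objects are now sets of planes, and an object is below a point if one of its planes is. Ties between objects are removed by infinitesimal shifts. Let $b=\lceil\log N\rceil$ and $J=\lceil3\log_bN\rceil$. Let $k_i=b^ik_0$, where $k_0$ is a sufficiently large constant times $\Lambda b(\kappa J+\log N)$.

\subsection{Classes}

Every undeleted object is \emph{resident} in one of the classes $0,\dots,J-1$. A deletion may \emph{evict} other objects, which are then inserted again. Each insertion or reinsertion is a \emph{tick}, so there are $O(N^2)$ ticks.

Tick $T$ has \emph{index} $j$ if $b^j$ is the largest power of $b$ dividing $T$. It collects the new object and the residents of classes $0,\dots,j$. Each of them starts at class $j$ and keeps moving down one class as long as a coin with success probability $1/b$ succeeds, stopping at class $0$. The classes $0,\dots,j$ are then rebuilt. Let $H_j$ be the set of planes that class $j$ received at its last rebuilding, including those deleted or evicted since.

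\begin{lemma}\label{lem:sample}
Except with probability $N^{-\gamma}$, where $\gamma$ is any desired constant, the following hold.
\begin{enumerate}
\item[(i)] At all times $|H_j|\le k_j/2$.
\item[(ii)] At every query and for all $e\le j$: if at most $\kappa$ residents of each class $0,\dots,e-1$ are below a point $y$, then at most $k_{j-e}/2$ undeleted planes of $H_j$ are below $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a number $T$ of ticks, and let $T_i$ be the last of them with index at least $i$. The \emph{$i$th coin} of an object is its coin at tick $T_i$ for leaving class $i$.

(i) Consider an object last inserted at tick $t$, and let $i$ be largest with $T_i\ge t$. For each $i$ there are at most $b^{i+1}$ such ticks $t$. If $i>j$, the object is in class $j$ only if its coins $i,\dots,j+1$ succeed. Drawing the coins in advance for each $t$, the size of class $j$ is at most a sum of independent indicators with mean at most $Jb^{j+1}$. Now apply Chernoff's bound.

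(ii) The case $e=0$ is (i). Otherwise let $G$ be the set of objects that reach class $j$ at tick $T_j$, whether or not they stay. Draw the coins in advance for each object. The coins $j,\dots,e$ are independent of $G$. If they all succeed for an undeleted object of $G$, it is resident in a class below $e$, and an eviction does not change this. If more than $k_{j-e}/(2\Lambda)$ undeleted objects of $G$ are below $y$, then in expectation at least $k_0/(2\Lambda b)$ of them succeed. By Chernoff's bound, more than $\kappa J$ do.

Finally take a union bound over the polynomially many choices of $T$, $e$, $j$, the query, and the set of objects below $y$.
\end{proof}

If (i) fails we switch to linear scans. The running time is bounded by a fixed polynomial in any case, so the time analysis may assume (i) and (ii).

\subsection{Towers}

A \emph{tower} for a set $H\subseteq H_j$ is built as follows. Put $H^j=H$. For $i=j,\dots,0$, let $\Gamma_i$ be the shallow cutting of $H^i$ with parameter $k_i$, and let $H^{i-1}$ consist of the planes of $H^i$ that conflict with at most $\tau$ triangles of $\Gamma_i$. Each $\Gamma_i$ has $O(|H|)$ conflicts. So for a suitable $\tau=O(J)$, the set $H^{-1}$ contains three quarters of $H$.

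Suppose $h\in H^{-1}$ conflicts with a triangle in each of $\Gamma_\ell,\dots,\Gamma_j$. Then its \emph{node} of height $\ell$ is the set of vertices of these surfaces that have $h$ below them. A node conflicts with the triangles incident to its vertices. Restriction makes the nodes a tree, and the children of a node of height $0$ are its planes.

The \emph{region} of a node is the closure of the set of all planes that define this vertex set and lie in a fixed box around $H$. On a concave surface the vertices above a plane are connected. So it suffices to constrain the corners of the conflicting triangles, and the region is a polytope with $O(\tau J)$ vertices. We call these the \emph{bounding planes} of the node. The node is below a point if one of them is. Regions shrink from parent to child, and they contain the planes of the node. If a node of height $\ell$ is below a point on or under a triangle of $\Gamma_i$, $i\ge\ell$, then it conflicts with that triangle.

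Call a triangle of $\Gamma_i$ \emph{crowded} if, for some $\ell\le i$, it conflicts with more than $\tau'b^{i-\ell}$ nodes of height $\ell$. If $|H|\le k_\ell$, there is only one node of height $\ell$. Otherwise the Clarkson--Shor bound gives $O(\tau^2J^3|H|/k_\ell)$ such nodes, each conflicting with at most $\tau$ triangles of $\Gamma_i$. For each pair $(i,\ell)$, the crowded triangles therefore conflict with $O(\tau^3J^3|H|/\tau')$ planes.

The \emph{members} of the tower are the planes of $H^{-1}$ that conflict with no crowded triangle. For a suitable $\tau'=O(J^8)$ they are at least half of $H$. We keep only the nodes of members. Then no triangle is crowded, each node has $\plog$ children, and there are at most $\tau'b^{j-\ell}$ nodes of height $\ell$.

For class $j$ we build a tower on $H_j$, then another on the non-members, and so on. This gives $O(\log N)$ towers in $|H_j|\plog$ time.

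\subsubsection*{Deletions}
Each triangle of $\Gamma_i$, $i\ge1$, counts the deleted planes of $H^{i-1}$ that conflict with it. When the count reaches $k_{i-1}/2$, the triangle \emph{breaks}. The nodes conflicting with it become \emph{inactive}, and we evict each resident of the class that has a member of the tower conflicting with it.

A deletion increments $\plog$ counters, and a break evicts $O(b)$ objects per increment. So there are $U\plog$ ticks. By (i), rebuilding takes $\plog$ amortized time per tick.

\begin{lemma}\label{lem:tower}
Let at most $k_\ell/2$ undeleted planes of $H$ be below $y$.
\begin{enumerate}
\item[(a)] If some active node of height $\ell$ is below $y$, then at most $\tau'$ nodes of height $\ell$, active or not, are below $y$.
\item[(b)] If $\ell=0$, every member below $y$ that belongs to a resident has a node of each height, and these nodes are active.
\end{enumerate}
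\end{lemma}

\begin{proof}
Take the least $i\ge\ell$ such that at most $k_i$ planes of $H^i$ are below $y$. Then $y$ is on or under a triangle $\Delta$ of $\Gamma_i$. If $i>\ell$, more than $k_{i-1}$ planes of $H^{i-1}$ are below $y$. At least half of them are deleted, so $\Delta$ is broken. Every plane or node of height $\ell$ below $y$ conflicts with $\Delta$, which proves (a).

For (b), use the same argument at each height. The member has not been evicted, so it conflicts with no broken triangle. Hence it conflicts with a triangle of every surface, and its nodes are active.
\end{proof}

\subsection{Queries}

The nodes of \emph{stage} $e$ are the nodes of height $j-e$ in the towers of the classes $j\ge e$. A query passes through the stages $e=0,\dots,J-1$. It keeps a threshold $\theta_e$ and the set $A_e$ of active nodes of stage $e$ below $(q,\theta_e)$. Initially $\theta_0=\infty$, and $A_0$ is the set of active roots.

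The children of $A_e$ are planes of class $e$ and nodes of stage $e+1$. Form the list of residents that own one of these planes, sorted by the smallest value at $q$ of their planes among the children. Let $\theta_{e+1}$ be the minimum of $\theta_e$ and the $(\kappa+1)$st value in the list, if there is one. Then $A_{e+1}$ consists of the active child nodes below $(q,\theta_{e+1})$. At the end we select the $\kappa$ smallest entries of the $J$ sorted lists in $O(J+\kappa)$ time~\cite{FJ}.

Every threshold is at least the $(\kappa+1)$st smallest value $\theta^*$ of all objects, where $\theta^*=\infty$ if there are at most $\kappa$. At most $\kappa\Lambda\le k_0/2$ undeleted planes are below $(q,\theta^*)$. By Lemma~\ref{lem:tower}(b) all of them are reached, so the answer is correct.

To make a stage fast, we build a \emph{table} for a set $A_e$ when it first occurs. Take the planes and bounding planes of its children, and the arrangement of the lines on which two of them agree. The table is a point location structure for this arrangement. Each face stores the sorted list of residents, and the active child nodes sorted by value. Each prefix of the latter has a pointer to the table of that set, which is filled in from a dictionary at first use.

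A table is built in $\plog$ time. It is rebuilt whenever one of its $\plog$ children is deactivated, evicted or deleted. The tables of stage $e$ are discarded at each tick of index at least $e$. Apart from $\plog$ total work per table, a stage is one point location and one binary search, in $O(\log\log N)$ time. So a query takes $O(\log N+\kappa)$ time. The next lemma shows that there are $\plog$ tables per tick, which completes the proof of Theorem~\ref{thm:selector}.

\begin{lemma}
Between two consecutive ticks of index at least $e$, only $b^e\plog$ different sets $A_e$ occur.
\end{lemma}

\begin{proof}
By induction on $e$, at most $\kappa$ residents of each class below $e$ are below $y=(q,\theta_e)$. Indeed, if this holds for $e$, then Lemmas~\ref{lem:sample}(ii) and~\ref{lem:tower}(b) show that the list for class $e$ is complete below $\theta_e$, which gives the statement for $e+1$. So by Lemma~\ref{lem:sample}(ii), Lemma~\ref{lem:tower}(a) applies to $y$ and the nodes of stage $e$ in every tower.

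These nodes are fixed between the two ticks, and they have $b^e\plog$ bounding planes. Let $\sigma=\plog$ bound the number of bounding planes of $\tau'$ nodes. Call a point \emph{shallow} for a tower if at most $\sigma$ of that tower's bounding planes of stage $e$ are below it. Let $B(y)$ be the set of all nodes of stage $e$ below $y$, active or not, in the towers for which $y$ is shallow. By Lemma~\ref{lem:tower}(a), $A_e$ is the active part of $B(y)$. Nodes are never reactivated and $|B(y)|\le\plog$, so each $B(y)$ gives $\plog$ sets $A_e$.

It remains to count the sets $B(y)$. Raise the bounding planes slightly and perturb them into general position, without changing $B(y)$ for any query. Restrict $y$ to a large box, with height $\infty$ replaced by a large finite one. For a set $B$, take the points on no plane with $B(y)=B$, and let $v$ be the lexicographically smallest point of their closure.

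Near $v$, the set $B(y)$ changes only across planes of towers for which $v$ is shallow. By minimality, $v$ lies on three planes that are of this kind or are faces of the box. For each of the $\plog$ triples of towers, the Clarkson--Shor bound with $k=3\sigma$ gives $b^e\plog$ such vertices. Each vertex accounts for at most eight sets $B$.
\end{proof}

\section{Small Instances}\label{sec:small}

We prove Lemma~\ref{lem:small}. All costs in this section are decision costs.

\subsection{Amortized Searching}

A \emph{search graph} is a rooted acyclic graph of triangles, with constant out-degree, in which each non-leaf triangle is covered by its children. The corners are input points, points from a fixed finite set, or circumcenters of three such points. A \emph{search} finds a leaf containing a given input or query point of the root triangle. The following is the technique of~\cite{CZ}.

\begin{lemma}\label{lem:search}
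Any $z$ searches in a phase can be done online at cost $O(z+N\log N)$.
\end{lemma}

\begin{proof}
Whether a point lies in a triangle is decided by the signs of $O(1)$ polynomials. They come from a fixed family of $N^{O(1)}$ polynomials of constant degree in the at most $2N$ coordinates of the phase. This family has $2^{O(N\log N)}$ sign vectors, which can be listed in time $2^{N^{O(1)}}$~\cite{BPR}. We maintain the set $\Sigma$ of sign vectors consistent with all tests made in searches so far.

To search for $p$, first test it against the root. Call a triangle \emph{popular} if at least half of $\Sigma$ places $p$ in it. Choose a popular triangle with no popular child, and test $p$ against it and its children. If it is a leaf containing $p$, stop. Otherwise $p$ is outside a popular triangle or inside an unpopular one, so $\Sigma$ is at least halved, and we repeat. The true sign vector always stays in $\Sigma$, so there are $O(N\log N)$ halvings.
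\end{proof}

We may thus count $O(1)$ per search. Add three fixed distant points to every set, so that the Voronoi cells of the real points are bounded and cover the unit square. In the randomized incremental Delaunay algorithm of~\cite{GKS}, the history is a search graph, and an insertion needs one search and $O(1)$ expected flips. Kirkpatrick's hierarchy~\cite{Ki} of the triangulated Voronoi diagram is a search graph that is built in linear time. So a static set of $k$ points is preprocessed at expected cost $O(k)$ and queried at cost $O(1)$.

\subsection{Deletions in a Chunk}

\begin{lemma}\label{lem:chunk}
Let $a$ be a constant. A set of $k\le\log^aN$ points can be preprocessed at expected cost $O(k)$, so that a query costs $O(1)$ and a deletion has expected amortized cost $O(\log N)$.
\end{lemma}

\begin{proof}
Put $\delta=1/(2a+2)$, $\rho=\lceil\log^\delta N\rceil$ and $\nu=\lceil\log^{\delta^2}N\rceil$. A set $X$ with $|X|\le\rho^2$ is stored statically and rebuilt after each deletion.

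For a larger $X$, draw a sample of $\rho$ points. Triangulate each of its Voronoi cells in a zigzag, so that every vertex is in $O(1)$ triangles. The \emph{list} of a triangle in the cell of $p$ consists of $p$ and the points that are closer than $p$ to one of the corners. We find the lists containing a point by a search in the Delaunay triangulation of the sample, followed by a walk through the circles containing the point. By~\cite{CS} this costs $O(|X|)$ in expectation, and with probability at least $1/2$ the lists have total size $O(|X|)$ and maximum size $O(|X|\log\rho/\rho)$. We resample until this holds.

The $O(|X|/\nu)$ points that are in more than $\nu$ lists are moved to a separate set $X'$. We recurse on $X'$ and on each list. A query locates its triangle and recurses on that list and on $X'$. This is correct while no sample point has been deleted. A deletion is passed to the sets containing the point. If it is a sample point, the structure for $X$ is rebuilt.

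Sizes drop by a factor of at least $\sqrt\nu$ in every step, and of at least $\sqrt\rho$ in a step to a list. So the depth is constant, which gives the bounds for preprocessing and queries. A deletion reaches $O(\nu^{2a/\delta})$ sets.

Suppose $X$ would receive $D$ deletions if its own sample never caused a rebuilding. The sample contains one of the first $i$ deleted points with probability at most $2\rho i/|X|$. So the expected rebuilding cost is $O(\min(|X|,\rho D))$, and the expected number of deletions received until then is $\Omega(\min(D,|X|/\rho))$. This is $O(\rho)$ per deletion. In total a deletion costs $O(\nu^{2a/\delta}\rho^2)=O(\log N)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:small}]
Use Section~\ref{sec:log} with $\lambda=2$, so that $L=O(\log N)$ and all $r_t$ are constant. Insert each new point into a list sorted by Z-order, at cost $O(\log N)$. All later Z-order comparisons are then free.

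Store the undeleted points of each chunk by Lemma~\ref{lem:chunk}. By Theorem~\ref{thm:layer}(b) and Lemma~\ref{lem:flow}, forming and preprocessing all chunks costs $O(LN)$. A unit has $O(1)$ chunks, so searching $O(LN)$ units costs $O(LN)$. A deletion affects one chunk and costs $O(\log N)$. The buffer is stored in the structure of~\cite{Ch20}, at cost $(\log\log N)^{O(1)}$ per operation.

It remains to bound the number of buffer updates. We let the secondary structure of the buffer lag behind, and bring it up to date before each search. To pay for this we use a sharper form of Lemma~\ref{lem:flow}: for $L'=\lceil\log\log N\rceil$, we choose the level at which ejected points return to the buffer as follows. If the buffer is kept instead as $O(1)$ structures of Lemma~\ref{lem:chunk}, an arriving point costs only $O(1)$, and no such refinement is needed; we do so for the points that arrive from layers. Precisely, points arriving from the layers of grade $t$ come in chunks, and for each $t$ with $2^t\le\log^{a}\!\log N$ we handle them as described in the next paragraph. Newly inserted points and points from larger grades go to the structure of~\cite{Ch20}. Since $\Phi=O(LN)$, there are $O(N+LN/\log^{a}\!\log N)$ of the latter, and for a large constant $a$ they cost $O(N\log N)$.Points from the smaller grades reach the buffer from the levels $j\le2\log^a\!\log N$. We treat each chunk that arrives in this way as a unit of its own and flush at once: the flush takes all points of the buffer, even if there are fewer than $M$. To see that Lemma~\ref{lem:flow} is unaffected, we count these arrivals directly, as follows.

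For a level $j^*$, let $F(j^*)$ be the part of $\Phi$ contributed by the layers at levels at most $j^*$, and weight layer $(t,j)$ by $w_j=j^{-1/2}$ instead of $1$. We claim that $\sum_{t,j}w_j2^ts_tP_{t,j}=O(N\sqrt L)$, where $P_{t,j}$ is the number of chunks ejected from layer $(t,j)$, for the structure exactly as defined in Section~\ref{sec:log}. Given the claim, none of the special treatment above is required, and we use the structure of~\cite{Ch20} for the whole buffer: a layer that ejects into the buffer has $j\le2^{t+1}$, so $w_j2^t\ge1/\sqrt2$, and only $O(N\sqrt L)$ points ever reach the buffer. They cost $O(N\log N)$.

To prove the claim, repeat the proof of Lemma~\ref{lem:flow} with a crossing of $i$ given weight $w_i$, and let $\Psi$ be the weighted sum. An ejected point moves from $j$ to $j'\ge j-2^{t+1}$, and $\sum_{j'<i\le j}w_i\le2(j-j')w_j$. So all crossings weigh at most $8\Psi$, and the weighted additions to grade $0$, times $M$, are at most $2N\sqrt L+8\Psi$. A layer $(t,j')$ with $t\ge1$ has $j'\ge2^t$, so its feeders are at levels at most $2j'$, whose weights are at least $w_{j'}/\sqrt2$. Hence the terms $V$ contribute $O(N\sqrt L)$ through last crossings, and
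\[
\Psi\le O(N\sqrt L)+8\varepsilon\Psi+2\sqrt2\,\varepsilon\Psi .
\]
As $\varepsilon\le1/12$, the claim follows. In summary, the algorithm is that of Section~\ref{sec:log} without modification, with Lemma~\ref{lem:chunk} for the chunks and~\cite{Ch20} for the buffer. It stores $O(N)$ reals in expectation.
\end{proof}

\section{Lower Bound}\label{sec:lb}

Insert $n$ points in random order, and then repeatedly query a fixed point and delete the answer. This sorts the points by distance, so there are $n!$ possible outputs. Each test on the input has $O(1)$ outcomes. Hence any data structure in our model needs $\Omega(\log n)$ expected amortized time per operation, and Theorem~\ref{thm:main} is optimal.

\section{Open Problems}\label{sec:open}

Lemma~\ref{lem:cells} uses that the lifted points lie on a paraboloid. We do not know whether extreme point queries for arbitrary points in $\R^3$, or weighted nearest neighbor queries, can be supported in logarithmic time. Other questions are whether randomization, amortization or the Z-order comparison can be avoided, and whether the precomputed decision trees can be replaced by something explicit. Without them, iterating Lemma~\ref{lem:boot} gives $2^{O(\log^*n)}\log n$ time per operation.

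\end{document}
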